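\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{summary}[theorem]{Summary}
\numberwithin{equation}{theorem}

\def\CC{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\FF{{\mathbb F}}
\def\VV{{\mathcal V}}
\def\Cl{{\rm Cl}}
\def\rk{{\rm rk}\,}
\def\ord{{\rm ord}}
\def\dist{{\rm dist}}
\def\ini{{\rm in}}

\title[Picard numbers of Fano threefolds]{The Picard number of \\ $\varepsilon$-log canonical Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
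We show that the maximal Picard number of an $\varepsilon$-log canonical Fano threefold has order $\varepsilon^{-3}$. For $\varepsilon$-log canonical weak log Fano pairs of dimension three, the order is $\varepsilon^{-7}$. The upper bounds need no torus action, and both orders are attained by toric threefolds.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Fano variety} is a normal complex projective variety with ample anticanonical divisor. It is \emph{$\varepsilon$-log canonical} if all its log discrepancies are at least $\varepsilon$. For fixed dimension and fixed $0<\varepsilon\le 1$, these varieties form a bounded family, by Alexeev~\cite{Al} for surfaces and by Birkar~\cite{Bi2} in general. In particular, their Picard numbers are bounded in terms of $\varepsilon$. The growth of this bound governs the size of any explicit classification.

For surfaces, Alexeev and Mori~\cite{AM} gave the bound $128\varepsilon^{-5}$. H\"attig, Hausen and Springer~\cite{HHS} classified the $1/k$-log canonical del Pezzo surfaces with a torus action for $k=1,2,3$, finding the maximal Picard numbers $4$, $8$ and $12$. Recently, Bie~\cite{Bie} proved a bound of order $\varepsilon^{-3}$, which is optimal for smooth rational log Calabi--Yau pairs. For threefolds, there are bounds under strong assumptions on the singularities; see for instance~\cite{Ni,Kal,DN}. The optimal dependence on $\varepsilon$ is known for the anticanonical volume, by Jiang and Zou~\cite{JZ} in dimension three and by Bie, Du and Yu~\cite{BDY} in all dimensions. We know of no such result for the Picard number beyond dimension two.

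In this article we settle dimension three. We bound the rank of the divisor class group $\Cl(X)$, which is at least the Picard number $\rho(X)$.

\begin{theorem}
\label{thm:fano}
There are absolute constants $C,c>0$ such that, for all $0<\varepsilon\le1$, every $\varepsilon$-log canonical Fano threefold $X$ satisfies
\[
\rk\Cl(X) \ \le \ C\varepsilon^{-3},
\]
and some $\varepsilon$-log canonical toric Fano threefold has $\rho(X)\ge c\varepsilon^{-3}$.
\end{theorem}

The boundedness theorem of~\cite{Bi2} holds more generally for weak log Fano pairs. There the answer is different.

\begin{theorem}
\label{thm:pairs}
There are absolute constants $C,c>0$ with the following property. Let $(X,\Delta)$ be a projective $\varepsilon$-log canonical pair of dimension three, where $\Delta\ge0$ is a $\QQ$-divisor and $-(K_X+\Delta)$ is nef and big. Then
\[
\rk\Cl(X) \ \le \ C\varepsilon^{-7}.
\]
For every $0<\varepsilon\le1$, some toric pair of this kind has $\rho(X)\ge c\varepsilon^{-7}$.
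\end{theorem}

A log terminal variety of Gorenstein index $\iota$ is $1/\iota$-log canonical. Moreover, divisors of non-positive discrepancy can be extracted~\cite[Cor.~1.4.3]{BCHM}. This gives the following.

\begin{corollary}
A log terminal Fano threefold of Gorenstein index $\iota$ has Picard number $O(\iota^3)$. Over a pair as in Theorem~\ref{thm:pairs} there are $O(\varepsilon^{-7})$ exceptional divisors of non-positive discrepancy.
\end{corollary}

The guiding picture is the one used in~\cite{HHS}. A $1/k$-log canonical toric Fano variety is given by a lattice polytope which is \emph{almost $k$-hollow}: the origin is its only interior point in $k\ZZ^n$. Theorem~\ref{thm:pairs} corresponds to counting the lattice points of the polytope and Theorem~\ref{thm:fano} to counting its vertices. Without a torus action, we replace the polytope by the set of valuations of log discrepancy at most one. As in~\cite{Bi2}, a bounded complement provides toroidal models, and these cut the set into convex pieces. Each divisor of $X$ to be counted is then a lattice point of a piece or is attached to one as what we call a \emph{twig}. Section~\ref{sec:toroidal} shows that a piece with $O(k^7)$ lattice points carries only $O(k^3)$ divisors of a Fano threefold. The reason is that twigs force kinks in the log discrepancy function, and such kinks lie on few lines.

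To control the number and size of the pieces, we pass to a terminal Mori fibre space, as in~\cite{Ji,JZ}. Section~\ref{sec:dp} treats bases of dimension at most one by a height estimate. Conic bundles are treated in Sections~\ref{sec:base} and~\ref{sec:conic}. There the number of valuations on the base and the length of the fibres above them cannot be estimated separately. The key is a second convex function on the base, constructed in Proposition~\ref{prop:ahat}, which measures the fibre lengths and allows us to bound the product of the two quantities. Our constants are not explicit.

\tableofcontents

\section{Background on log discrepancies}

We fix notation and the setting of the proofs. Throughout, $\varepsilon=1/k$ with an integer $k\ge2$; this is no loss of generality. The constants in $\ll$, $\gg$ and $O(\cdot)$ are absolute. We use the terminology of~\cite{KM}.

\begin{summary}
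Let $L$ be a function field of dimension $n$ over $\CC$. A \emph{divisorial valuation} is a positive multiple of $\ord_E$ for a prime divisor $E$ on a normal model. It is \emph{integral} if its values lie in $\ZZ$. We identify $E$ with $\ord_E$.

A \emph{tensor of degree $m\ge1$} is a non-zero $s\in(\bigwedge^n\Omega_{L/\CC})^{\otimes(-m)}$. On every normal model it defines $B_s=m^{-1}{\rm div}(s)$ with $K+B_s\sim_\QQ0$. The log discrepancy function $A_s$ of $B_s$ is homogeneous and independent of the model, and $mA_s$ takes integer values on integral valuations. For a valuation $v$ of a finite extension of $L$, one has $A_s(v)=A_s(v|_L)$. Every $\QQ$-divisor $D\sim_\QQ-K$ on a projective model is of the form $B_s$. We then write $A_D$ for $A_s$, and $D$ for $B_s$ on any model.
\end{summary}

\begin{summary}
\label{sum:cbf}
Let $T\to\PP_1$ be a contraction of a normal projective variety, with fibres $F_c$ and fibre class $F$. Let $D\ge0$ be log canonical on the generic fibre with $K_T+D\sim_\QQ\delta F$. Denote by $a_c(D)$ the infimum, over the prime divisors $E$ lying over $c$, of the log discrepancy of $E$ divided by $E(F_c)$. The canonical bundle formula~\cite{Am,FG} gives
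\[
a_c(D)\ \le\ 1, \qquad\qquad \sum_{c\in\PP_1}(1-a_c(D))\ \le\ \delta+2 .
\]
\end{summary}

\begin{summary}
\label{sum:tree}
Let $w$ be a divisorial valuation of $L$, extended to $\bar L$, and let $F$ be a smooth conic over $L$ with a coordinate $x$ over $\bar L$. The Gauss valuations
\[
\textstyle\sum c_i(x-\xi)^i\ \mapsto\ \min(w(c_i)+i\alpha),\qquad \xi\in\bar L,\ \alpha\in\RR,
\]
form a metric tree with length parameter $\alpha$; see~\cite{BR}. Every divisorial valuation of $L(F)$ extending $w$ is the restriction of a point of this tree. The points of $F(\bar L)$ are ends, and we call the line joining two of them an \emph{axis}. If $p$ has degree $d$ on $F$, then $v\mapsto v(p)$ is $d$-Lipschitz.

Let $s$ be a tensor of $L(F)$ with $B_s$ effective on $F$. The \emph{mass} of a direction in the tree is the sum of the coefficients of $B_s$ at the ends in this direction. The total mass is two, and the outgoing slope of $A_s$ in any direction equals one minus its mass; compare~\cite[Sec.~3]{BDY}. In particular, $A_s$ is convex and $1$-Lipschitz on the tree.
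\end{summary}

\begin{construction}
\label{constr:setup}
Let $(X,\Delta)$ be as in Theorem~\ref{thm:pairs}. We speak of the \emph{Fano case} if $\Delta=0$ and $-K_X$ is ample. Let $\VV$ be the set of prime divisors of $X$. We pass to a small $\QQ$-factorialization, which changes neither $\VV$ nor $\Cl(X)$.

By base point freeness, there is a $1/k$-log canonical boundary $B_0\sim_\QQ-K_X$. There are an absolute integer $N$ and a log canonical boundary $B^+$ with $N(K_X+B^+)\sim0$: apply~\cite[Thm.~1.7]{Bi1} after a $(-K_X)$-MMP. Set
\[
B:=(1-\eta)B^++\eta B_0,\qquad A:=A_B,\qquad A^+:=A_{B^+},
\]
where $0<\eta\le 1/(4N)$ is a small absolute rational number, fixed in Section~\ref{sec:toroidal}. Then $A\ge\eta/k$ on integral valuations.

We call a prime divisor $E$ over $X$, or over a finite cover of $X$, \emph{good} if $A_D(E)\le1$ for all effective $D\sim_\QQ-K_X$. All prime divisors of a terminalization of $X$ are good, in particular those of $\VV$. Running the MMP on it, we obtain a $\QQ$-factorial terminal Mori fibre space $Y\to Z$ all of whose prime divisors are good. The base $Z$ is a point, $\PP_1$ or a rational surface.
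\end{construction}

The Fano case enters only through the following observation.

\begin{lemma}
\label{lem:sep}
In the Fano case, let $E_0,\dots,E_q\in\VV$ be distinct and let $\theta_1,\dots,\theta_q\ge0$ have sum one. Then $A_D(E_0)>\sum\theta_iA_D(E_i)$ for some effective $D\sim_\QQ-K_X$.
\end{lemma}

\begin{proof}
By ampleness, some $D$ contains $E_1,\dots,E_q$ but not $E_0$.
\end{proof}

\section{Lattice points of hollow convex sets}

In this section we give the toric examples and prove the combinatorial statements needed for the upper bounds.

\begin{example}
\label{ex:toric}
Let $k$ be large and consider the polytope
\[
R:=\{(x,y,z);\ z\le k,\ \ y\le k(z+1),\ \ |x|\le k((k+1)y+z+1)\}.
\]
An interior point of $R$ has $-1<z<k$. If it lies in $k\ZZ^3$, we get successively $z=0$, $y=0$ and $x=0$. So $R$ is almost $k$-hollow. Put $q(y,z):=y^2+yz+z^2$. Let $P\subseteq R$ be the convex hull of the five points $(\pm1,0,0)$, $(0,1,0)$, $(0,0,-1)$, $(0,-1,k)$ and of the lattice points
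\[
(1-q(y,z),\,y,\,z),\qquad k^2/4\le y\le k^2/2,\quad k/2\le z\le k .
\]
All these points are primitive, and the origin is interior to the hull of the first five. Thus $P$ defines a $1/k$-log canonical toric Fano threefold $X_P$.

Triangulate the grid of pairs $(y,z)$ with edge directions $(1,0)$, $(0,1)$, $(1,-1)$. For each triangle, let $\ell$ be the affine function agreeing with $q$ at its vertices. Then $\ell<q$ at all other points of $\ZZ^2$, and $-\ell\gg k^4$ at the five special points. Hence $x\le1-\ell(y,z)$ defines a triangular facet of $P$. So the interior grid points give $\gg k^3$ vertices lying only on triangular facets. Their divisors are $\QQ$-Cartier, and $\rho(X_P)\gg k^3$.

Over each $(y,z)$ in the middle half of the grid, $P$ contains a segment of length $\gg k^4$. Taking $y,z$ coprime, we find $\gg k^7$ primitive lattice points in $P$. Extract the corresponding divisors by a projective $\QQ$-factorial toric modification. The crepant boundary is effective, so we obtain a pair as in Theorem~\ref{thm:pairs} of Picard number $\gg k^7$.
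\end{example}

\begin{summary}
\label{sum:lattice}
We use three classical facts in dimension at most three.

(i) \emph{Flatness}; see~\cite{KL}. A compact convex set with at most one lattice point has width $O(1)$ with respect to some primitive integral linear form. Thus, if $(c/k)Q$ has no non-zero lattice point, where $c\gg1$, then $Q$ has such a \emph{flat form} of width $O(k)$.

(ii) \emph{Vertices}; see~\cite{An}. For a vertex $p$ of a lattice polygon $\Pi$, let $T_p\ge1/2$ be the area of the triangle formed by $p$ and its two neighbours. Then
\[
\textstyle\sum_p T_p^{1/3}\ \ll\ {\rm area}(\Pi)^{1/3}.
\]
Indeed, after an affine map $\Pi$ has area one and bounded diameter. Now $T_p$ is at most the product of the two edge lengths and the exterior angle at $p$, and the inequality of the means applies. By Pick's formula, a planar convex set with $n$ lattice points contains only $O(n^{1/3})$ lattice points \emph{in convex position}, meaning that none is a convex combination of the others.

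(iii) \emph{Scaling}. Let a convex set $Q\ni0$ contain $n$ lattice points and let $0<a\le1$. If the lattice points of $aQ$ are not collinear, then there are $O(a^2n)$ of them. To see this, triangulate their hull using all of them and dilate by $\lfloor1/a\rfloor$.
\end{summary}

\begin{proposition}
\label{prop:lines}
Let $H\subseteq\ZZ^2$ be finite and let its convex hull $\Pi$ contain $n$ lattice points. Assume that for every $v\in H$ there is a non-zero integral linear form $\gamma$ such that
\[
\textstyle\sum\theta_i|\gamma(u_i-v)|\ \le\ 1/2
\]
whenever $v=\sum\theta_iu_i$ is a convex combination of points of $\Pi$. Then $H$ is covered by $O(n^{1/3})$ lines.
\end{proposition}

\begin{proof}
We may assume $\dim\Pi=2$. The boundary is covered by $O(n^{1/3})$ lines. Let $v\in H$ be interior. Choose lattice coordinates $(x,y)$ with $v=0$ and $\gamma$ a multiple of $y$. For $j=0,\pm1$, the line $y=j$ meets $\Pi$ in an interval $I_j=[l_j,r_j]$. By assumption, $0\notin I_1+I_{-1}$. So we may assume $\bar r:=(r_1+r_{-1})/2<0<r_0$.

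The right boundary of $\Pi$ is affine over $[-1,0]$ and over $[0,1]$, but not over $[-1,1]$. Hence $p=(r_0,0)$ is a vertex, and $r_0\ge1$. Writing $v$ as a convex combination of the three points $(r_j,j)$, we get $r_0/(r_0-\bar r)\le1/2$. Thus $r_0-\bar r\ge2$.

On the cone $\sigma_p$ spanned by $\Pi-p$, the linear form $-x+y(r_1-r_{-1})/2$ is therefore at least $2|y|$. It equals one at $e=(-1,0)$ and is at least two at all other non-zero lattice points of $\sigma_p$. So $v\in p+\RR e$, where $e$ is a vertex of the hull of the non-zero lattice points of $\sigma_p$. These vertices lie in a triangle of area $T_p$, so there are $O(T_p^{1/3})$ of them. Summing over $p$ gives the assertion.
\end{proof}

\begin{proposition}
\label{prop:volume}
Let $r\le3$ and let $l$ be the last coordinate on $\RR^r$. Let $A$ be a continuous convex homogeneous function on $\{l\ge0\}$ which is $O(1)$-Lipschitz along $\ker l$ and $\gg1/k$ at the non-zero lattice points.
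\begin{enumerate}
\item We have $l(v)\ll k^rA(v)$.
\item Let $H$ be a set of lattice points with $A\le1$, such that any two of them with the same value of $l$ have distance $O(k^2(1+l))$. Then $|H|\ll k^7$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), assume $l(v)=1$ and let $C$ be a large constant. Dirichlet's theorem gives $1\le q\ll(Ck)^{r-1}$ such that $qv$ is within $1/(Ck)$ of a lattice point with $l=q$. Hence $qA(v)\gg1/k$.

For (ii), the case $r\le2$ follows from (i). Let $r=3$, put $P:=\{A\le1\}$ and let $M\ll k^3$ be the maximum of $l$ on $P$. Take a flat form $\varphi$ of $P$, and let $\bar\varphi$ be its restriction to $\ker l$. If $\bar\varphi=0$, then $M\ll k$ and $|H|\ll k\cdot(k^3)^2$.

Let $\bar\varphi\ne0$. As $P$ contains a disc of radius $\gg1$ in $\ker l$, we have $\|\bar\varphi\|\ll k$. By the Lipschitz property, there is a linear projection onto $\ker\varphi$ which preserves $l$ and maps $P$ into $RP_0$, where $P_0:=P\cap\ker\varphi$ and $R\ll k/\|\bar\varphi\|$. Let $\psi$ be a flat form of $P_0$, and let $e$ generate $\ZZ^3\cap\ker\varphi\cap\ker l$. The set $H$ lies on $O(k(1+M))$ lines parallel to $e$.

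If $\psi(e)\ne0$, each line has $O(Rk)=O(k^2)$ lattice points in $P$, and $|H|\ll k^6$. If $\psi(e)=0$, then $l=j\psi$ on $\ker\varphi$ with $|j|\le\|\bar\varphi\|$. Thus $M\ll R|j|k\ll k^2$. Each line then has $O(k^4)$ points of $H$, and $|H|\ll k^7$.
\end{proof}

\section{Divisors on toroidal models}
\label{sec:toroidal}

We first count the elements of $\VV$ belonging to a single cone. Then we construct toroidal models with few cones. Toroidal pairs are strict, but not necessarily complete.

\begin{summary}
\label{sum:twigs}
Let $(W,\Sigma)$ be a toroidal pair with log discrepancy function $A_\Sigma$. The points of its cones are the \emph{monomial} valuations. Let $v$ be $j\ge1$ times a primitive lattice point of a cone. Let $D_v$ be the divisor of its ray on a subdivision, with open stratum $D_v^\circ$. For a prime divisor $\Gamma\subseteq D_v^\circ$, choose parameters $u,z$ at the generic point of $\Gamma$ with $D_v=\{u=0\}$. The \emph{twig} $[v,\Gamma]$ is the valuation which is monomial in $u,z$ with weights $j,1$. It does not depend on the choices.

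\emph{A prime divisor $E$ with centre in $\Sigma$ and $A_\Sigma(E)\le1$ is monomial or a twig.} Indeed, on a suitable regular subdivision the centre lies on a single boundary divisor $\{u=0\}$. If $u,z_1,\dots,z_q$ are parameters at the centre, then $A_\Sigma(E)\ge\sum E(z_i)$, with equality only if $E$ is monomial in these parameters.

Write the tensor of a divisor $D\sim_\QQ-K$ locally as $f$ times a generator of $-m(K_W+\Sigma)$. Then $A_D(v)=A_\Sigma(v)-v(f)/m$. If $D$ is effective on $W\setminus\Sigma$, then $f$ is regular there, and $A_D$ is convex and piecewise linear on each cone. Set $\mu_D(v,\Gamma):=\ord_\Gamma(\ini_vf)/m$, where $\ini_v$ denotes the initial form, and $\mu:=\mu_B$. We have $A([v,\Gamma])\ge A(v)+1-\mu(v,\Gamma)$, and thus
\begin{equation}
\label{eq:mass}
A([v,\Gamma])\le1\quad\Longrightarrow\quad\mu(v,\Gamma)\ge A(v).
\end{equation}
If $W$ comes with a toroidal morphism to a base $S$, we call $[v,\Gamma]$ \emph{relative} if it has the same restriction to $\CC(S)$ as $v$.
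\end{summary}

\begin{definition}
A \emph{chart} is a cone $\sigma$ with $O(1)$ faces of a toroidal pair $(W,\Sigma)$ over a toroidal base, where $\CC(W)$ is finite over $\CC(X)$, such that
\begin{enumerate}
\item all prime divisors of $W\setminus\Sigma$ are good,
\item $\sum_\Gamma\mu(v,\Gamma)\ll1$ for each non-zero lattice point $v\in\sigma$, the sum running over the relative twigs.
\end{enumerate}
We set $Q_\sigma:=\{v\in\sigma;\ A(v)\le1\}$ and denote by $n_\sigma$ its number of lattice points. An element of $\VV$ is a \emph{point of $\sigma$} if it is the restriction of a lattice point of $Q_\sigma$. It is a \emph{twig of $\sigma$} if it is the restriction of a relative twig $[v,\Gamma]$ with $v\in Q_\sigma$. We fix one such representative for each of them.
\end{definition}

\begin{proposition}
\label{prop:count}
A chart $\sigma$ has $O(n_\sigma+k^2)$ points and twigs. In the Fano case, moreover:
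\begin{enumerate}
\item The points of $\sigma$ are in convex position, so $O(n_\sigma^{1/3})$ of them lie in any given affine plane.
\item There are $O(k)$ twigs $[v,\Gamma]$ of $\sigma$ with $v$ on any given line.
\item If $n_\sigma\ll k^7$, then $\sigma$ has $O(k^3)$ points and twigs.
\end{enumerate}
\end{proposition}

We say that a twig $[v,\Gamma]$ is of \emph{class $a$} if $4a/5<A(v)\le a$. Here $a$ runs through the powers $(4/5)^i$, $i\ge0$, and only $a\gg1/k$ occurs. By~\eqref{eq:mass}, each $v$ carries $O(1/a)$ twigs of $\sigma$ of class $a$.

\begin{lemma}
\label{lem:line}
In the Fano case, there are $O(1/a)$ twigs $[v,\Gamma]$ of $\sigma$ of class $a$ with $v$ on any given line.
\end{lemma}

\begin{proof}
If the line passes through the origin, then~\eqref{eq:mass} leaves $O(1/a)$ choices of $\Gamma$. Each occurs at most twice by Lemma~\ref{lem:sep}, since $A_D([v,\Gamma])$ is convex in $v$.

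Otherwise, discard the twigs at the first and last occurring point, and let $\tau$ be the cone spanned by these two points. On the segment between them we have $A\le a$. Take a subdivision containing $\tau$. The stratum of $\tau$ is a curve $C$, and $D_v^\circ$ is a $\CC^*$-bundle over $C$ for $v$ interior to $\tau$.

Consider a remaining twig $[v,\Gamma]$ and suppose that $\Gamma$ dominates $C$. Then the Newton segment of $\ini_vf$ has lattice length at least $m\mu(v,\Gamma)$. Its end points yield
\begin{equation}
\label{eq:kink}
A(u)\ \ge\ \ell(u)+\tfrac12\mu(v,\Gamma)\,|\gamma(u)|
\end{equation}
on $\tau$, where $\ell$ is linear with $\ell(v)=A(v)$, and $\gamma\ne0$ is integral with $\gamma(v)=0$. Averaging over the two lattice neighbours of $v$ on the line gives $a\ge4a/5+2a/5$, a contradiction. So $\Gamma$ is the fibre $\Gamma_p$ over a point $p\in C$. Whether such a twig is relative depends only on the image of $\tau$ in the base, and not on $v$.

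At $p$, expand the function $f$ of $D$ in toric monomials $\chi^\nu$ and a coordinate $z$ along $C$. Then
\begin{equation}
\label{eq:max}
A_D([v,\Gamma_p])\ =\ \max\,\bigl(1-(\langle\nu,v\rangle+i)/m\bigr),
\end{equation}
the maximum running over the terms $\chi^\nu z^i$ of $f$. This is convex in $v$, so each $p$ occurs at most twice.

It remains to count the points $p$. Orient the line. By symmetry, it suffices to consider those $v$ at which the right derivative of $A$ is non-negative. Let $v_1$ be the first of them. On a short interval to the right of $v_1$, the function $A$ equals $-\langle\nu,\cdot\rangle/m$ for a single exponent $\nu$, and this linear function is non-decreasing along the line. Let $v^*$ be a lattice point on a ray through the interior of the interval. The term $\chi^\nu z^i$ with $i=m\mu(v^*,\Gamma_p)$ occurs in $f$. So~\eqref{eq:max} gives
\[
\mu(v^*,\Gamma_p)\ \ge\ -\langle\nu,v\rangle/m\ \ge\ A(v_1)\ >\ 4a/5
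\]
for each of our twigs $[v,\Gamma_p]$. Hence there are $O(1/a)$ points $p$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
By Summary~\ref{sum:lattice}~(iii), the set $aQ_\sigma$ has $O(a^2n_\sigma+ak)$ lattice points. Multiplying by $1/a$ and summing over the classes gives the first statement. Assertion (i) follows from Lemma~\ref{lem:sep} and convexity of all $A_D$, and (ii) from Lemma~\ref{lem:line}.

We prove (iii). Let $\varphi$ be a flat form of $Q_\sigma$. Apply Summary~\ref{sum:lattice}~(ii) on each of the $O(k)$ level sets of $\varphi$. By H\"older's inequality, $\sigma$ has $O(k^{2/3}n_\sigma^{1/3})=O(k^3)$ points.

Now fix a class $a$. We claim that the points $v$ of the twigs of class $a$ lie on $O(ak+a^{4/3}k^3)$ lines. By flatness, the lattice points of $aQ_\sigma$ in any plane through the origin lie on $O(ak)$ lines. So we may assume that $\sigma$ has dimension three, that $v$ is interior and that $\varphi(v)\ne0$. Then $D_v^\circ$ is a torus, and $\Gamma$ is cut out by a $v$-homogeneous Laurent polynomial $g$. Let $\gamma$ be the difference of two vertices of its Newton polytope. Since $g^{m\mu(v,\Gamma)}$ divides $\ini_vf$, the inequality~\eqref{eq:kink} holds on $\sigma$. For a convex combination $v=\sum\theta_iu_i$ of points of $aQ_\sigma$, it gives $\sum\theta_i|\gamma(u_i)|\le1/2$. Moreover, $\gamma$ is not constant on the plane $\varphi=\varphi(v)$, because $\gamma(v)=0\ne\varphi(v)$.

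Thus Proposition~\ref{prop:lines} applies in each of these $O(ak)$ planes. Unless the lattice points of $aQ_\sigma$ are collinear, we need in total
\[
\ll\ (ak)^{2/3}(a^2k^7)^{1/3}\ =\ a^{4/3}k^3
\]
lines. This proves the claim. By Lemma~\ref{lem:line}, there are $O(k+a^{1/3}k^3)$ twigs of class $a$, and the sum over the classes is $O(k^3)$.
\end{proof}

We turn to the construction of charts.

\begin{construction}
\label{constr:param}
Let $L:=\CC(Z)$, let $F$ be the generic fibre of $Y\to Z$, let $r:=\dim F$ and let $\Xi\subseteq F$ be the support of $B^+$. For $r=3$, the varieties $F$ are bounded by~\cite{Kaw}. So a basis of sections of a fixed multiple of $-K_F$, which we take to be $-3K_F$ for $r\le2$, embeds $F$ into a projective space of bounded dimension, with $F$ and $\Xi$ of bounded degree. The pair $(F,\Xi)$ is then an $L$-point $b$ of a fixed Chow variety.

By~\cite[Thm.~1.1]{ADK}, a dominant morphism of projective varieties becomes, after birational modifications, a toroidal morphism of smooth projective varieties with simple normal crossing boundaries, such that the interior of the source embeds into the complement of a prescribed proper closed subset. Apply this to the universal family and use noetherian induction. We obtain finitely many locally closed pieces $\mathcal B$ of the Chow variety, one of which contains $b$, each with the following data.
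\begin{itemize}
\item A toroidal morphism $\mathcal X\to\bar{\mathcal B}$ with $\mathcal B$ open in the interior of $\bar{\mathcal B}$. For $b'\in\mathcal B$, the fibre $\mathcal X_{b'}$ maps birationally onto $F_{b'}$, and its interior embeds into $F_{b'}\setminus\Xi_{b'}$.
\item A finite set $\mathcal P$ of rational functions on $\mathcal X$, given as quotients of forms not vanishing identically on any $F_{b'}$. For each point of $\mathcal X$, it contains local equations of the boundary components and \emph{log coordinates} $p_1,\dots,p_r$. These are local units off the boundary whose logarithmic differentials form a basis of the relative logarithmic one-forms.
\item A projective embedding of $\bar{\mathcal B}$ such that $\mathcal B$ is the locus where no coordinate vanishes.
\end{itemize}
We call the ratios $\beta_i\in L^*$ of the coordinates of $b$ the \emph{parameters} of the embedding of $F$.
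\end{construction}

\begin{proposition}
\label{prop:model}
Let $(S,\Sigma_S)$ be a toroidal model of $L$ such that the parameters are units on $S\setminus\Sigma_S$. Then there is a toroidal model $(W,\Sigma)$ of $\CC(X)$, proper and toroidal over $S$, such that $W\setminus\Sigma$ is open in the family of the $F_{b(s)}\setminus\Xi_{b(s)}$, $s\in S\setminus\Sigma_S$, and the following hold.
\begin{enumerate}
\item Over each cone $\tau$ of $S$ there are $O(1)$ cones of $W$. Each has the form
\[
\sigma=\{(u,w)\in\RR_{\ge0}^n\times\tau';\ \pi(u)=h(w)\},
\]
with the integer points as its lattice. Here $\tau'\subseteq\tau$ is a subcone, $\pi$ is from a fixed finite list of integer matrices, $h$ is integral linear, and the coordinates $u_i$ are the values on certain functions from $\mathcal P$.
\item If $D\sim_\QQ-K$ is effective on $F$, then $A_D$ is $O(1)$-Lipschitz on the fibres of $\sigma\to\tau$, and $\sum_\Gamma\mu_D(v,\Gamma)\ll1$, the sum running over the relative twigs at $v$.
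\end{enumerate}
\end{proposition}

\begin{proof}
Subdivide each cone of $S$ along the $O(1)$ hyperplanes $w(\beta_i)=0$. Then $b$ extends to a morphism of log schemes $S\to\bar{\mathcal B}$. Let $W$ be the base change of $\mathcal X$ in fine saturated log schemes. It is log smooth over $S$, hence toroidal~\cite{Kat}, and its cones are the stated fibre products. If $p=(p_1,\dots,p_r)$ are log coordinates at a point of the closure of a stratum, then the valuations of its cone restrict to Gauss valuations on $L[p]$. A valuation of $L(p)$ has at most $[L(F):L(p)]\ll1$ extensions. Hence only $O(1)$ strata of $W$ lie over given strata of $S$ and $\mathcal X$. This proves (i).

Write the tensor of $D$ as $f$ times the $(-m)$-th power of the product of $d\log p_1\wedge\dots\wedge d\log p_r$ with a logarithmic volume form of $S$. The zeros and poles of $f$ on $F$ have degree $O(m)$. By B\'ezout's theorem, there is a non-trivial relation $\sum c_if^i=0$ of bounded degree in $f$, with $c_i\in L[p]$ of degree $O(m)$. The continuous function $v(f)$ is at every point one of the quotients $(v(c_i)-v(c_j))/(j-i)$. So it is $O(m)$-Lipschitz on the fibres.

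Finally, fix $v$ and consider the relative twigs $[v,\Gamma]$ at whose centres a given $p$ consists of log coordinates. On initial forms of $L[p]$, the valuation $\ord_\Gamma$ is a multiple of the order along a homogeneous prime. The sum of these multiples over all $\Gamma$ above a given prime is at most $[L(F):L(p)]$. The initial form of the relation shows $\ord_\Gamma(\ini_vf)\le\ord_\Gamma(\ini_vc_i)$, where $i$ is the lowest index occurring in it. Summing over $\Gamma$ gives $O(m)$.
\end{proof}

On relative twigs we have $\mu=\eta\mu_{B_0}$. We now fix $\eta$ so small that $\sum_\Gamma\mu(v,\Gamma)\le1/2$ in Proposition~\ref{prop:model}, and that $\eta B_0$ has multiplicity at most $1/2$ at every smooth point of $F$.

\begin{summary}
\label{sum:dichotomy}
Suppose that $B^+$ has no component in $W\setminus\Sigma$. Then $A_\Sigma\le A^+$, the function $A^+$ is linear on each cone, and $A^+([v,\Gamma])=A^+(v)+1$. So each $E\in\VV$ with a centre on $W$ is a divisor of the smooth variety $W\setminus\Sigma$, or is monomial, or is a twig $[v,\Gamma]$ with $A^+(v)=0$. For a relative twig, \eqref{eq:mass} gives $A(v)\le1/2$.

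Let the base be a point or a curve. We explain how Proposition~\ref{prop:volume} applies to a cone $\sigma$. Take for $l$ the primitive form proportional to the base coordinate; the factor is bounded. If $\sigma$ lies over the zero cone, it is an orthant, and we take any coordinate instead. Extend $A$ to the half space $l\ge0$ of the span of $\sigma$ by
\[
v\ \mapsto\ \min\{A(v')+C\|v-v'\|;\ v'\in\sigma,\ l(v')=l(v)\},
\]
with $C$ a large constant. A lattice point outside $\sigma$ has a negative coordinate, so the extension is at least one there. Hence the hypotheses of Proposition~\ref{prop:volume} hold. In particular, $\|v\|\ll k^{\dim\sigma}A(v)$ on every cone over the zero cone.
\end{summary}

\section{Bases of dimension at most one}
\label{sec:dp}

We will use that for any normal variety $U$ birational to $X$, the rank of $\Cl(X)$ is at most $\rk\Cl(U)$ plus the number of $E\in\VV$ which are not divisors of $U$.

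\begin{proposition}
\label{prop:point}
If $Z$ is a point, then $\rk\Cl(X)\ll k^7$, and $\rk\Cl(X)\ll k^3$ in the Fano case.
\end{proposition}

\begin{proof}
The model $W$ has $O(1)$ cones, and all are charts. By Summary~\ref{sum:dichotomy}, each $E\in\VV$ exceptional over $Y$ is a point or twig of one of them. Write $v\in Q_\sigma$ as $(x,l)$. Then $A(x,0)\ll1+l$, and hence $\|x\|\ll k^2(1+l)$. Proposition~\ref{prop:volume} gives $n_\sigma\ll k^7$, and Proposition~\ref{prop:count} applies.
\end{proof}

\begin{proposition}
\label{prop:curve}
If $Z=\PP_1$, then $\rk\Cl(X)\ll k^7$, and $\rk\Cl(X)\ll k^3$ in the Fano case.
\end{proposition}

\begin{lemma}
\label{lem:lct}
If $Z=\PP_1$, then there is a rational $\theta\gg k^{-2}$ such that $(F,B+\theta D)$ is klt for every effective $D\sim_\QQ-K_F$.
\end{lemma}

\begin{proof}
We work on the generic fibre of $W$. It is a resolution of $F$ from a bounded family, so its discrepancies are bounded. With Proposition~\ref{prop:model}~(ii), this gives $v(D)\ll\|v\|\ll k^2A(v)$ for monomial $v$. Take $\theta$ to be a small multiple of $k^{-2}$. Then all monomial valuations have positive log discrepancy. Pass to a regular subdivision on which the part $G$ of $B+\theta D$ outside $\Sigma$ avoids the nodes of $\Sigma$. The local intersection numbers of $G$ with $\Sigma$ and its multiplicities off $\Sigma$ are at most $1/2+O(\theta)<1$. By inversion of adjunction, $\Sigma+G$ is log canonical, and it is klt off $\Sigma$. The assertion follows.
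\end{proof}

The next lemma is the height estimate. For similar uses of extremal rays and thresholds on the fibre, see~\cite{Ji}.

\begin{lemma}
\label{lem:height}
Let $g\colon T\to\PP_1$ be a contraction of a projective $\QQ$-factorial klt variety with $-K_T$ nef over $\PP_1$. Assume that the generic fibre $F$ is a smooth Fano variety of dimension $r\le2$. Let $B\ge0$ satisfy $K_T+B\sim_\QQ\delta F$ with $0\le\delta\ll1$. Let $0<\theta<1$ be such that $(F,B+\theta D)$ is klt for all effective $D\sim_\QQ-K_F$. Let $\Xi$ be a union of horizontal components of $B$ of coefficient $\gg1$.

Embed $F$ by means of a splitting of $g_*\mathcal O(-3K_T)$ into line bundles, trivialized over $\PP_1\setminus\{\infty\}$. Then the coordinates are sections of $-3K_T+dF$ with $d\ll1/\theta$, and the Chow point of $(F,\Xi)$ has degree $O(1/\theta)$ on $\PP_1$.
\end{lemma}

\begin{proof}
The non-klt locus of $(T,(1+\theta)B)$ is vertical. The divisor $K_T+(1+\theta)B\equiv(1+\theta)\delta F-\theta K_T$ is non-negative on vertical curves. By the cone theorem for arbitrary pairs~\cite[Thm.~1.1]{Fu}, its negative extremal rays are spanned by horizontal curves of degree at least $-6$. Hence $-K_T+hF$ is nef for some $h\ll1/\theta$.

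Write $g_*\mathcal O(-jK_T)=\bigoplus\mathcal O(d_i)$. Kawamata--Viehweg vanishing gives $H^1(T,-jK_T+dF)=0$ for $d>(j+1)h$. Thus $-d_i\ll j/\theta$. On the other hand, there is an effective $D\sim_\QQ-K_T-(d_i/j)F$. Summary~\ref{sum:cbf}, applied to $(1-\theta)B+\theta D$, gives $d_i\ll j/\theta$.

So we can choose $d\ll1/\theta$ such that $H:=-3K_T+dF$ is nef and the coordinates are sections of $H$. Counting sections of multiples of $H$ gives $H^{r+1}\ll1/\theta$. Then also $H^r\cdot\Xi\ll H^r\cdot B\ll1/\theta$. These two numbers bound the degrees of the Chow forms on $\PP_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:curve}]
Only finitely many exceptional divisors over $Y$ have $A\le1$; see~\cite[Prop.~2.36]{KM}. Let $T_1\to Y$ extract the vertical ones. Then $T_1$ is of Fano type over $\PP_1$. A $(-K)$-MMP over $\PP_1$ leads to a model $T$ with the same generic fibre and the same sections of $-jK+dF$. Embed $F$ as in Lemma~\ref{lem:height}, with $\theta$ from Lemma~\ref{lem:lct}. The parameters have degree $O(k^2)$. Each $p\in\mathcal P$ is a quotient of two sections of $-jK_{T_1}+dF$, where $j\ll1$ and $d\ll1/\theta$.

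Let $s$ be such a section and put $D:=(1-\theta)B+(\theta/j)\,{\rm div}(s)$ on $T_1$. For any component $E$ of the fibre $F_c$ of $T_1$, we have $1-a_c(D)\ge\theta E(s)/(jE(F_c))$. Let $h_c$ be the maximum of $|E(p)|/E(F_c)$ over all such $E$ and all $p\in\mathcal P$. Summary~\ref{sum:cbf} yields
\[
\textstyle\sum_c h_c\ \ll\ k^2 .
\]

Let $\Sigma_S\subseteq\PP_1$ consist of $\infty$, the zeros and poles of the parameters, and the points with $h_c\ge1$, with $a_c(B)\le1/2$ or with $a_c(B^+)\le1-1/N$. These are $O(k^2)$ points. Let $W$ be the model of Proposition~\ref{prop:model}. Then $B^+$ has no component in $W\setminus\Sigma$. Moreover, $\rk\Cl(W\setminus\Sigma)\le1$, as the fibres are irreducible. So we have to count the $E\in\VV$ with centre in $\Sigma$. Every cone of $W$ becomes a chart after removing finitely many other fibres.

No such $E$ lies over a point $c\notin\Sigma_S$. Indeed, we would have $E(F_c)=1$ because $a_c(B)>1/2$, and $E(p)\ge1$ for a local equation $p\in\mathcal P$ of a component of $\Sigma$. This contradicts $h_c<1$.

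Let $c\in\Sigma_S$ with $a_c(B)>1/2$. By Summary~\ref{sum:dichotomy}, no $E\in\VV$ over $c$ is a twig. So they are all monomial, with $E(F_c)=1$ and coordinates at most $h_c$. Their number is $O((1+h_c)^2)$, and $O(1+h_c)$ in the Fano case by convex position. The sum over $c$ is $O(k^4)$, respectively $O(k^2)$.

The remaining $E$ are points or twigs of the $O(1)$ cones lying over the zero cone or over the at most four points with $a_c(B)\le1/2$. A lattice point of such a $Q_\sigma$ has norm $O(k^2)$ if it is horizontal, and norm $O((1+h_c)l)=O(k^2l)$ otherwise. Proposition~\ref{prop:volume} gives $n_\sigma\ll k^7$, and Proposition~\ref{prop:count} finishes the proof.
\end{proof}

\section{Valuations on the base of a conic bundle}
\label{sec:base}

From now on $Z$ is a surface and $F$ is a conic over $L=\CC(Z)$. For a valuation $w$ of $L$, set
\[
a(w):=\min\{A(v);\ v|_L=w\},\qquad a^+(w):=\min\{A^+(v);\ v|_L=w\}.
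\]
The aim of this section is to describe the integral $w$ with $a(w)\le1$ and the fibres above them.

\begin{summary}
\label{sum:adm}
We call a function on valuations \emph{admissible} if it is the maximum of finitely many functions $A_{s_i}$. The moduli part of a log canonical Calabi--Yau fibration with generic fibre $\PP_1$ and effective horizontal boundary is b-semiample~\cite[Thm.~8.1]{PS}. Hence $a$ and $a^+$ are admissible. Rational convex combinations of admissible functions are admissible. A Galois invariant admissible function on a finite Galois extension of $L$ descends to an admissible function on $L$: replace a Galois stable set of tensors of equal degree by its elementary symmetric functions.

By a \emph{general member} we mean a general linear combination $s$ of the $s_i$, taken in a common degree $m\ge2$. Then $A_s\le\max A_{s_i}$. By Bertini's theorem, a lower bound in $[0,1/2]$ for $\max A_{s_i}$ on all integral valuations also holds for $A_s$. The same is true for such a bound on the horizontal curves of a ruling.
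\end{summary}

\begin{proposition}
\label{prop:ahat}
There are an admissible function $\hat a\le a$ and a number $\kappa\gg1/k$ such that the following hold for every integral valuation $w$ of $L$.
\begin{enumerate}
\item We have $a(w)\gg k^{-2}$.
\item If $a(w)\le2\kappa$, then $\hat a(w)\ge0$.
\item Any two points with $A\le1$ in the tree over $w$ have distance $O(k\lambda(w))$, where $\lambda(w):=2-\hat a(w)$.
\end{enumerate}
\end{proposition}

Assertion (i) is known; see~\cite{Ch}. We include its short proof.

\begin{proof}
The set $\Xi(\bar L)$ has between $2$ and $2N$ points. So its splitting field $L'$ has bounded degree $e$ over $L$. By the \emph{hull} we mean the union of the axes between points of $\Xi$. Any two points of the hull lie on one such axis. Away from the hull, $A$ increases with slope at least $1/2$, so it has a minimum point $v_0$ on the hull.

For distinct $\xi,\xi'\in\Xi$, choose $u_{\xi\xi'}\in L'(F)$ with divisor $\xi-\xi'$, such that $u_{\xi'\xi}=1/u_{\xi\xi'}$. A point $v$ of the corresponding axis with $v(u_{\xi\xi'})\in\ZZ$ has values in $e^{-1}\ZZ$ on $L'(F)$. Thus $A(v)\ge4\kappa$ at these points, where $\kappa:=\eta/(4ek)$. Applying Dirichlet's theorem to the multiples of $v_0$, as in Proposition~\ref{prop:volume}~(i), gives (i).

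The divisors $B+\kappa(\xi'-\xi)$ are effective and klt on $F_{L'}$. Hence the functions
\[
a_{\xi\xi'}(w)\ :=\ \min_{v|_{L'}=w}\bigl(A(v)+\kappa\,v(u_{\xi\xi'})\bigr)
\]
are admissible on $L'$. Let $\hat a$ be their average over all ordered pairs. It does not depend on the choice of the $u_{\xi\xi'}$. So it is Galois invariant and descends to $L$. Evaluating at $v_0$ gives $a_{\xi\xi'}+a_{\xi'\xi}\le2a$, and thus $\hat a\le a$.

For (ii), we replace $w$ by an integer multiple and assume $\kappa\le a(w)\le2\kappa$. We claim $A(v)\ge\kappa\,\dist(v,v_0)$ on the hull. This is clear at distance at most one. Otherwise, the path from $v_0$ to $v$ meets a point with $A\ge4\kappa$ within distance one, and the claim follows by convexity. The functions $v(u_{\xi\xi'})$ are $1$-Lipschitz and locally constant off the hull. So $a_{\xi\xi'}(w)\ge\kappa\,v_0(u_{\xi\xi'})$, and $\hat a(w)\ge0$.

For (iii), project the two points to the hull. This moves each by at most two and does not increase $A$. If the projections have distance $d$ and lie on the axis of $\xi,\xi'$, then $a_{\xi\xi'}(w)+a_{\xi'\xi}(w)\le2-\kappa d$. For all other pairs the sum is at most two. Hence $\kappa d\ll1-\hat a(w)$.
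\end{proof}

\begin{construction}
\label{constr:S}
By~\cite[Thm.~1.2.7]{MP}, the surface $Z$ has Du Val singularities. Run the MMP on $Z$, take the minimal resolution of the outcome $Z_1$ and contract it to a surface $S$ equal to $\PP_2$ or $\FF_n$. If $Z_1$ has a ruling as its Mori fibre structure, we contract over its base. The tensors defining $a$ and $a^+$ have effective divisors on $Z$, and the resolution is crepant. So $a\le1$ and $a^+\le1$ on all curves of $S$.

Suppose that $S=\PP_2$ and that some exceptional divisor has $a\le1$. Then the divisors of the tensors defining $a$ have multiplicity at least one at its centre. We replace $S$ by the blow-up $\FF_1$ of that point; on the new curve, $a\le1$ and $a^+\le2$.

We call a curve of $S$ \emph{bad} if it is exceptional over $Z$. If $Z_1$ has Picard number one, then $n\le2$ and there are at most nine bad curves, all of bounded degree. Otherwise, the bad curves are fibres over points where $Z_1$ has a multiple fibre. By Summary~\ref{sum:cbf}, there are at most four of these.

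Fix a general member $s$ of $a$. Then $B_s$ is effective on $S$ and $A_s\gg k^{-2}$ on integral valuations. The negative section of $\FF_n$ has coefficient at least $1-2/n$ in $B_s$, so $n\ll k^2$.

A prime divisor $w$ over $S$ is \emph{light} if $a(w)>1/2$. An \emph{ordinary curve} is a curve of $S$ which is light and not bad. Let $\Omega$ be the set of integral valuations $w$ of $L$ with $a(w)\le1$ which are not ordinary curves.
\end{construction}

\begin{proposition}
\label{prop:ordinary}
We have $\rk\Cl(X)\le|\{E\in\VV;\ E|_L\in\Omega\}|+O(k^3)$.
\end{proposition}

The following lemma is a variant of the estimates in~\cite[Sec.~3]{Bie}.

\begin{lemma}
\label{lem:surface}
Let $T\to\PP_1$ be a smooth projective ruled surface with fibre class $F$. Let $D\ge0$ satisfy $K_T+D\equiv\delta F$ with $\delta\ge0$, and let its horizontal coefficients be at most $1-\varepsilon'$. Assume that every singular fibre is reduced, and is a chain or has all its coefficients at most $1/2$. Then $\rho(T)-2\le8(\delta+2)/\varepsilon'$.
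\end{lemma}

\begin{proof}
Put $K':=K_T+2F$, $\delta':=\delta+2$ and $q:=\rho(T)-2$. Then $K'^2=-q$ and $K'\cdot D=q-2\delta'$. Let $C$ be a horizontal component of $D$ with coefficient $b$. Adjunction gives $K'\cdot C+C^2\ge0$, and we have $K'\cdot C+bC^2\le\delta'F\cdot C$. Hence $K'\cdot C\le\delta'F\cdot C/\varepsilon'$. So the horizontal part contributes at most $2\delta'/\varepsilon'$ to $K'\cdot D$.

Smooth fibres and reduced chains contribute at most zero. On any other fibre, with $j$ components, the degrees of $K'$ are at least $-1$ and have sum $-2$. So it contributes at most $(j-2)/2$. Altogether, $q-2\delta'\le2\delta'/\varepsilon'+q/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ordinary}]
Each $E\in\VV$ is a point of the conic $F$, or restricts to an ordinary curve, or restricts to an element of $\Omega$. Let $n_w$ be the number of $E$ over the ordinary curve $w$. Remove from $X$ the divisors over $\Omega$ and all but one over each ordinary curve. The class group of what remains has rank at most $1+\rho(S)\le3$. So it suffices to show $\sum\max(n_w-1,0)\ll k^3$.

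Let $C\subseteq S$ be a general line if $S=\PP_2$, and a general very ample section with $C^2=n+2$ otherwise. Let $T$ be its preimage on a common log resolution of $X$ and $Y$ mapping to $S$. Let $D$ be the sum of $B|_T$ and the $O(1)$ fibres over the points of $C$ on bad curves. Then $K_T+D\equiv\delta F$ with $\delta\ll k^2$. Every fibre has a component of non-negative coefficient. This follows from goodness of the divisors of $Y$, and over the bad curves from $a\le1$.

So the negative part $D_-$ of $D$, if non-zero, has $D_-^2<0$. A component of negative intersection with $D_-$ is then $K_T$-negative, hence a $(-1)$-curve. Contracting such curves repeatedly, we make $D$ effective. Over an ordinary curve $w$, the fibres now have at least $n_w$ components. As $a(w)>1/2$, all of them have multiplicity one and coefficient at most $1/2$. Contract the remaining fibres to smooth ones and apply Lemma~\ref{lem:surface} with $\varepsilon'=\eta/k$.
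\end{proof}

For $S=\FF_n$, we also apply Summary~\ref{sum:tree} to the ruling. Let $t$ be a coordinate of the base vanishing at $c\in\PP_1$, and let $L=\CC(t,y)$. A \emph{half plane over $c$} consists of the Gauss valuations $w$ with
\[
w(y-\zeta)=\beta\in\RR,\qquad w(t)=l\ge0,
\]
where $\zeta$ is a Laurent polynomial in a root of $t$ of bounded order. Integrality of $w$ and of $(\beta,l)$ agree up to a bounded factor.

\begin{proposition}
\label{prop:omega}
The set $\Omega$ is contained in the union of
\begin{enumerate}
\item[(a)] the multiples of $O(1)$ curves of $S$,
\item[(b)] a set of $O(k^2)$ light prime divisors,
\item[(c)] $O(1)$ half planes.
\end{enumerate}
Moreover, $\lambda(w)\ll k^3$ for all $w\in\Omega$, and $\sum_{w\in\Omega}\lambda(w)\ll k^6$.
\end{proposition}

\begin{lemma}
\label{lem:halfplane}
Let $S=\FF_n$.
\begin{enumerate}
\item For $w$ over $c\in\PP_1$ with $w(t)=l$, we have $-\hat a(w)\ll k(a(w)+l)$.
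\item In a half plane, let $P:=\{a\le2\}$. Let $n_P$ be the number of its integral valuations, and let $\lambda_P$ be the maximum of $\lambda$ on $P$. Then $\lambda_P\ll k^3$ and $\lambda_Pn_P\ll k^6$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\hat a\le a$, the tensors defining $\hat a$ have effective divisors on $S$. So $\hat a\ge-1$ on horizontal curves. By Proposition~\ref{prop:ahat}~(ii), the function $(1-\kappa)a+\kappa\hat a$ is non-negative on horizontal curves. Summary~\ref{sum:cbf}, applied to a general member, shows that it is at least $-l$ at $w$. This is (i).

On a half plane, $a$ and $\hat a$ are convex, homogeneous and $1$-Lipschitz in $\beta$. We first show that the chord of $P$ at level $l$ has length $O(k^2(1+l))$. Take two rational points of level one and distance $d$, both with $a\le b$. After a sufficiently divisible base change $t=t_1^q$, the segment between them gives a reduced chain of $qd+1$ curves. This chain is the fibre over $c$ of a smooth ruled surface which elsewhere agrees with the pullback of $S$. The divisor of $s$ on this surface becomes effective after adding $q(b+1)$ times this fibre and $q$ times the fibre over $t=\infty$. Lemma~\ref{lem:surface} gives $d\ll k^2(1+b)$. The chord bound follows by homogeneity.

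Let $M$ be the maximum of $l$ on $P$. At non-zero lattice points we have $a\gg k^{-2}$. So Proposition~\ref{prop:volume}~(i), with $k^2$ in place of $k$, gives $M\ll k^4$. By flatness, either $M\ll k^2$ or all chords are $O(k^2)$. In both cases $n_P\ll k^6$, and we are done if $\hat a\ge-2$ on $P$.

Now let $w_0\in P$ satisfy $\hat a(w_0)<-2$. Then $\hat a<0$ on $P':=(w_0+P)/2$. By Proposition~\ref{prop:ahat}~(ii), the set $(c'/k)P'$ has no lattice point for a small constant $c'$. So some primitive form $q\beta-pl$ with $q\ge0$ has width $O(k)$ on $P'$, and hence on $P$. If $q=0$, then $M\ll k$. This gives $n_P\ll k^4$, and $\lambda_P\ll k^2$ by (i).

Let $q>0$. Then $q\ll k$, since $(1,0)\in P$. Every point of $P$ of level $l$ is within $O(k/q)$ of $(l/q)(p,q)$. Hence the chords are $O(k)$, and $M\,a(p,q)\ll k$. If $\hat a(p,q)<0$, then $a(p,q)\gg1/k$. This gives $M\ll k^2$, $n_P\ll k^3$, and $\lambda_P\ll k^3$ by (i). If $\hat a(p,q)\ge0$, then $\lambda_P\ll k$ by the Lipschitz property, while $M\ll k^3$ and $n_P\ll k^4$.
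\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:omega}]
A curve of $S$ which is not light has coefficient at least $1/2$ in $B_s$. By degree and by Summary~\ref{sum:cbf}, there are $O(1)$ of these. Together with the bad curves, they give (a). Each has $O(k^2)$ multiples in $\Omega$. On the $j$-th multiple, $\lambda\ll kj$: use Lemma~\ref{lem:halfplane}~(i) for fibres, and $\hat a\ge-2$ on all other curves of $S$. If $S=\PP_2$, there is nothing else in $\Omega$.

Let $S=\FF_n$. Over the points with $a_c(B_s)>1/2$, all divisors with $A_s\le1$ have multiplicity one and are light. They are extracted by successive point blow-ups which keep $B_s$ effective. By Lemma~\ref{lem:surface}, there are $O(k^2)$ exceptional ones. Each has $\lambda\ll k$. We put them into (b).

Let $c$ be one of the at most four remaining points. Choose $y$ such that $y=\infty$ is not in $B_s$, and view the horizontal part of $B_s$ as a weighted set of Puiseux series. There are at most five minimal closed discs of mass greater than $1/3$, single points being allowed. Let $\Lambda$ consist of the barycentres of the points of $B_s$ in these discs. It is stable under the Galois group of $\CC((t))$, and every open disc missing $\Lambda$ has mass at most $1/3$.

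Let $w\in\Omega$ lie over $c$, and extend it to $\overline{\CC(t)}(y)$. Let $\zeta$ be the barycentre of those $\zeta'\in\Lambda$ for which $w(y-\zeta')$ is maximal. There are $O(1)$ possibilities for $\zeta$, each of bounded degree over $\CC((t))$. The decomposition group of $w$ fixes $\zeta$, so $w$ is integral on $L(\zeta)$. Its projection $w'$ to the axis from $\zeta$ to $\infty$ is integral as well. The distance $d$ from $w$ to $w'$ is the log discrepancy of $w$ for the tensor $(d\log(y-\zeta)\wedge d\log t)^{-1}$, and hence an integer. If $d=0$, we put $w$ into (c). As $\Omega$ is finite, we may truncate the series $\zeta$ for this purpose.

If $d\ge1$, the direction from $w'$ to $w$ is an open disc missing $\Lambda$. Its mass $\mu$ is at most $1/3$, and
\[
1\ \ge\ A_s(w)\ \ge\ A_s(w')+(1-\mu)d .
\]
Hence $d=1$ and $A_s(w')\le\mu$, and $w$ is a light prime divisor. For a given disc, $w$ is determined by $w'$, which runs through the integral multiples of a fixed valuation. So there are $O(\mu k^2)$ choices. The discs attached to one axis are disjoint and have total mass at most two. This gives $O(k^2)$ further elements of (b). They satisfy $a(w')\le2$ and $\lambda(w)\le\lambda(w')+1$, so $\lambda(w)\ll k^3$ by Lemma~\ref{lem:halfplane}~(ii). The same lemma bounds the contribution of (c) to the sum.
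\end{proof}

\section{Counting the divisors of a conic bundle}
\label{sec:conic}

We now cover the divisors over $\Omega$ by charts. The toroidal model provided by Proposition~\ref{prop:model} may have about $k$ cones over a half plane. In the Fano case this is too many, and we merge the relevant parts into boundedly many larger charts.

\begin{proposition}
\label{prop:conic}
The number of $E\in\VV$ with $E|_L\in\Omega$ is $O(k^7)$, and $O(k^3)$ in the Fano case.
\end{proposition}

\begin{proof}
In a cone of a model from Proposition~\ref{prop:model}, the lattice points over a given $w$ lie on a line. The functions of $\mathcal P$ have bounded degree on $F$. So, by Proposition~\ref{prop:ahat}~(iii), only $O(k\lambda(w))$ of these points have $A\le1$. For $w=0$ there are $O(k)$, and on ordinary curves we have $\lambda\ll k$. By Proposition~\ref{prop:omega}, each cone therefore has $O(k^6)$ such points over any ray of the base.

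\emph{Step 1: single rays.} Let $w$ be a prime divisor over $S$. Apply Proposition~\ref{prop:model} to a neighbourhood of its generic point, with boundary $w$. Take it so small that $W\setminus\Sigma$ is open in $Y$ and disjoint from $B^+$. We obtain $O(1)$ charts with $n_\sigma\ll k^6$. By Summary~\ref{sum:dichotomy}, every $E\in\VV$ over a multiple of $w$ is a point or twig of one of them. By Proposition~\ref{prop:count}, there are $O(k^6)$ such $E$, and $O(k^3)$ in the Fano case. This settles part (a) of Proposition~\ref{prop:omega}.

If $w\in\Omega$ is light, only the lattice points over $w$ itself matter. Then there are $O(k^4)$ such $E$, and $O(k)$ in the Fano case by Proposition~\ref{prop:count}~(i) and~(ii). This settles part (b).

\emph{Step 2: a model with $O(k)$ cones.} For part (c) we have $S=\FF_n$. Let $\PP_{1,K}$, where $K=\CC(t)$, be the generic fibre of the ruling. Away from the bad curves, $Y$ gives a regular conic bundle over it. Add to $B$ the fibres over the horizontal bad curves. Contracting as in the proof of Proposition~\ref{prop:ordinary}, we complete the conic bundle to a relatively minimal regular one on which this divisor is effective. Embed $F$ by a splitting as in Lemma~\ref{lem:height}, and apply that lemma over $\bar K$. We can take $\theta\gg1/k$, and even $\theta\gg1$ if $B^+$ has no point of coefficient one on $F$. So the parameters have degree $O(k)$ on $\PP_{1,K}$, and degree $O(1)$ in the latter case.

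The minimum of $A^+$ on the tree over a curve $w$ is attained at a valuation with values in $e^{-1}\ZZ$, where $e=[L':L]$ as before. So $eN\,a^+(w)\in\ZZ$. Hence the horizontal curves of $S$ with $a^+<1$ have bounded total degree over $\PP_1$.

Let $\Lambda_1\subseteq S$ be the union of these curves, the horizontal bad curves, and the curves $y=\zeta$ and $y=\infty$ bounding our half planes. Let $\Lambda_2$ be the union of $\Lambda_1$, the horizontal zeros and poles of the parameters, and the point at infinity of $\PP_{1,K}$ used for the splitting. Then $\Lambda_1$ has degree $O(1)$ over $\PP_1$, and $\Lambda_2$ has degree $O(1/\theta)$.

Fix one of the points $c$ carrying half planes. Near $F_c$, take the minimal log resolution of $F_c+\Lambda_i$. The ends of its dual tree come from the original fibre, from the branches of $\Lambda_i$ and from their Puiseux pairs. So there are $O(\deg\Lambda_i)$ ends. Contracting the chains of exceptional curves of valency two, we obtain a toroidal model $S_i$ with $O(\deg\Lambda_i)$ cones. The valuations of the half planes over $c$ are monomial on $S_1$ and on $S_2$.

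Let $W$ be the model of Proposition~\ref{prop:model} over $S_2$. After shrinking around $c$, all prime divisors of $W\setminus\Sigma$ are divisors of $Y$ not contained in $B^+$. So the $O(1/\theta)=O(k)$ cones of $W$ are charts, and each $E\in\VV$ over our half planes is a point or twig of one of them. By Proposition~\ref{prop:omega} and the bound over rays,
\[
\textstyle\sum_\sigma n_\sigma\ \ll\ k\sum_{w\in\Omega}\lambda(w)+k\cdot k^6\ \ll\ k^7 .
\]
Proposition~\ref{prop:count} now gives the bound $O(k^7)$. In the Fano case it gives $O(k^3)$ if $B^+$ has no point of coefficient one on $F$.

\emph{Step 3: divisors with $A^+>0$ which are monomial.} From now on we are in the Fano case, and $\xi_\infty\in\Xi$ has coefficient one. A point $E$ of $\sigma$ with $A^+(E)>0$ lies on one of the $N$ affine planes $A^+=j/N$, where $1\le j\le N$. By Proposition~\ref{prop:count}~(i), the number of all these $E$ is
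\[
\textstyle\ll\ \sum_\sigma n_\sigma^{1/3}\ \ll\ k^{2/3}(k^7)^{1/3}\ =\ k^3 .
\]
Every remaining $E$ equals $v$ or $[v,\Gamma]$ for a lattice point $v$ with $A^+(v)=0$ and $A(v)\le1$. In the second case, $\Gamma$ lies in no horizontal component of $\Sigma$. So the direction from $v$ to $E$ in the tree contains no point of $\Xi$, and $\dist(v,E)=A^+(E)=1$.

\emph{Step 4: merging the charts.} If $\Xi$ has a second point of coefficient one, call it $\xi_0$. Otherwise $\xi_\infty$ is $L$-rational, and we let $\xi_0$ be the barycentre of the other points of $\Xi$ in the affine line $F\setminus\{\xi_\infty\}$. By the slope formula, in every tree all minimum points of $A^+$ lie on the axis from $\xi_0$ to $\xi_\infty$. We call it the \emph{main axis}. It contains the points $v$ of Step~3.

Both ends are defined over a field $L''=L(\sqrt\alpha)$. Let $x\in L''(F)$ have divisor $\xi_0-\xi_\infty$. We claim that $v(\alpha)$ is even for every integral valuation $v$ of $\CC(X)$ on the main axis. Otherwise the Galois involution would fix the extension of $v$ and act trivially on its residue field. But the involution sends $x$ to $b/x$ with $b\in L''$. So it inverts, up to a constant, the transcendental residue of a suitable monomial in $x$. This proves the claim.

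By Step~1, we may discard the $E$ over the $O(1)$ rays of $S_1$. Let $\tau$ be one of the $O(1)$ two-dimensional cones of $S_1$, with closed stratum $o$. Let $w$ be a curve near $o$ which is not in the boundary. Then $w$ is not bad, and $a^+(w)=1$. Choose a divisor $E_w$ of $Y$ over $w$. As $A^+(E_w)\le1$, it has multiplicity one and minimizes $A^+$. So it lies on the main axis, and by the claim $L''/L$ is unramified along $w$. Hence the normalization of $S_1$ in $L''$ is toroidal over $o$.

The class group of the henselian local ring of a toroidal surface is generated by the boundary curves. So there is an \'etale neighbourhood $U$ of a point over $o$, with boundary $\Sigma_U$, on which we can rescale $x$ by an element of $\CC(U)$ to achieve $E_w(x)=0$ for all curves $w$ of $U\setminus\Sigma_U$. Here we have chosen an extension of each $E_w$. Consider the toroidal pair
\[
W':=U\times\PP_1,\qquad\Sigma':=(\Sigma_U\times\PP_1)\cup(U\times\{0,\infty\}),
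\]
with $x$ as the coordinate of $\PP_1$. The prime divisors of $W'\setminus\Sigma'$ are unramified over points of $F$ or over the $E_w$. So they are good. As $B$ has degree two on $F$, we have $\sum_\Gamma\mu(v,\Gamma)\le2$ for the relative twigs at any $v$. Thus $\tau\times\RR_{\ge0}$ and $\tau\times\RR_{\le0}$ are charts. They have $n_\sigma\ll k^7$ by Propositions~\ref{prop:ahat}~(iii) and~\ref{prop:omega}.

Let $E$ be a remaining divisor over the interior of $\tau$. Since $E(\alpha)=v(\alpha)$ is even, $E$ extends to an integral valuation centred on $W'$. The integer $A_{\Sigma'}(E)$ is the distance from $E$ to the main axis, which is at most one by Step~3. So $E$ is either monomial on $W'$ or a relative twig at $v$. Hence it is a point or twig of one of the two charts, and Proposition~\ref{prop:count}~(iii) bounds the number of these $E$ by $O(k^3)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:fano} and~\ref{thm:pairs}]
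Take $Y\to Z$ from Construction~\ref{constr:setup}. The upper bounds are Proposition~\ref{prop:point} if $Z$ is a point and Proposition~\ref{prop:curve} if $Z$ is a curve. If $Z$ is a surface, they follow from Propositions~\ref{prop:ordinary} and~\ref{prop:conic}. The lower bounds are given by Example~\ref{ex:toric} with $k=\lfloor1/\varepsilon\rfloor$ for small $\varepsilon$, and by $\PP_3$ otherwise.
\end{proof}

\end{document}
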